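\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{defn}[subsection]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cA}{{\mathcal A}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mass}{mass}

\begin{document}

\title[Systoles and abelian covers of hyperbolic manifolds]
{Systoles, minimal varieties, and abelian covers of hyperbolic manifolds}
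\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed arithmetic hyperbolic $n$-manifold of simplest type.
We construct finite covers of $X$, of volume $V\to\infty$, in which every
closed minimal variety of dimension $k\ge 2$ has volume at least
$V^{(k-1)/(n-1)-o(1)}$, and at least $V^{1-o(1)}$ if $k>(n+1)/2$.
It follows that real hyperbolic manifolds exhibit power-law systolic freedom,
over $\Z$ and over every $\Z/m$, in each dimension $n\ge 6$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $Y$ be a closed Riemannian $n$-manifold, and let $A$ be $\Z$ or $\Z/m$
with $m\ge 2$. The invariants studied here go back to M.~Berger~\cite{Ber}.

\begin{defn} \label{def:systole}
The {\it $k$-systole} $\sys_k(Y;A)$ is the greatest lower bound of the volumes
of Lipschitz $k$-cycles that represent non-zero classes in $H_k(Y;A)$.
A simplex with coefficient $a$ is counted with weight equal to the least
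absolute value of an integer representing $a$.
\end{defn}

Our subject is the following question. Given $\varepsilon>0$, is there a
constant $C$ such that the closed hyperbolic $n$-manifolds with injectivity
radius at least $1$ and finite systoles all satisfy
\begin{equation} \label{eq:question}
\sys_k(Y;A)\cdot\sys_{n-k}(Y;A)\le C\cdot\vol(Y)^{1+\varepsilon}\,?
\end{equation}
A sequence of manifolds of bounded geometry for which \eqref{eq:question}
fails, for some $\varepsilon>0$ and every $C$, is said to have
{\em power-law systolic freedom}.

In variable curvature, the inequality with $\varepsilon=0$ was disproved by
M.~Gromov over $\Z$, see \cite{G}, and by M.~Freedman \cite{Fr} over $\Z/2$.
Freedman and M.~Hastings \cite{FH} obtained power-law freedom over $\Z/2$, on
manifolds assembled from quantum codes. For $k=1$ and $A=\Z/2$ it cannot occur,
by a theorem of H.~Alpert, A.~Balitskiy, and L.~Guth~\cite{ABG}.
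The first locally symmetric examples are due to M.~Fr\k{a}czyk and
B.~Lowe~\cite{FL}. They are octonionic hyperbolic manifolds, with $n=16$ and
$k=2$. The proof depends on a uniform decay of matrix coefficients, which
the group $SO(n,1)$ does not have.

For real hyperbolic manifolds, power lower bounds on higher systoles have been
derived from the injectivity radius of congruence covers, see Guth and
A.~Lubotzky \cite{GL} and M.~Belolipetsky and S.~Weinberger \cite{BW}.
The exponents are too small to contradict \eqref{eq:question}, and there is
a geometric reason. In a principal congruence cover of prime level and
volume $V$, a closed, totally geodesic $k$-manifold has lifts of volume about
$V^{k(k+1)/n(n+1)}$. The exponents for $k$ and $n-k$ add up to less than~$1$.

We answer question \eqref{eq:question} in the negative by passing to further
covers. (Manifolds of simplest type are recalled in section~\ref{sec:walls};
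they exist in every dimension. Theorem~\ref{thm:varifold} gives a stronger
statement, about all minimal varieties.)

\begin{thm} \label{thm:main}
Let $X$ be a closed arithmetic hyperbolic manifold of simplest type, of
dimension $n\ge 6$. Then $X$ has finite covers $Y_j$, with all Betti numbers
$b_0,\dots,b_n$ positive and with injectivity radius tending to infinity, that
have the following property. If $2\le k<\frac{n-1}{2}$ and $\varepsilon>0$,
then for all large $j$ and all $A$,
\begin{equation} \label{eq:main}
\sys_k(Y_j;A)\cdot\sys_{n-k}(Y_j;A)\ge
\vol(Y_j)^{1+\frac{k-1}{n-1}-\varepsilon}.
\end{equation}
\end{thm}

The idea is to let a path keep a record of the totally geodesic hypersurfaces,
or ``walls,'' that it crosses. In a deep congruence cover the walls can be
colored so that two walls of one color are never close. The record is the
number of crossings of each color, mod~$2$. A random linear compression of
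the record defines an abelian cover, whose degree accounts for almost all of
the volume. A minimal variety of dimension at least $2$ spreads so quickly that
most of its paths keep meeting new colors. It therefore produces many different
records, and the compression identifies few of them. This bounds the first
factor in \eqref{eq:main}. The second factor is bounded by a spectral estimate
for the same cover.

From geometry we use M.~Anderson's monotonicity formula \cite{An}, the maximum
principle, and the method of \cite{FL} of playing the growth of a minimal
variety against a spectral gap. The use of walls to produce homology comes from
J.~Millson~\cite{Mi}; see also \cite{BHW}. From combinatorics we borrow the
list-decoding argument of V.~Zyablov and M.~Pinsker \cite{ZP}, and the trace
method for random signings and abelian lifts of graphs, as developed in
\cite{BL}, \cite{MOP}, \cite{JMOPT}. Almost optimal spectral gaps for flat
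unitary bundles over such manifolds were obtained in a different way by
M.~Magee and J.~Thomas~\cite{MT}.

Our estimates do not decide \eqref{eq:question} when $|n-2k|\le 1$. This is why
the dimensions $4$ and $5$ are absent from Theorem~\ref{thm:main}.

The paper is organized in four further sections:

\begin{itemize}
\item In section~\ref{sec:varifolds}, we reduce Theorem~\ref{thm:main} to a
statement about stationary varifolds, and prove two lemmas on their growth.
\item In section~\ref{sec:walls}, we color the walls and construct the covers.
\item In section~\ref{sec:high}, we treat varifolds of dimension $k>(n+1)/2$,
by means of an averaging operator.
\item In section~\ref{sec:all}, we treat all dimensions $k\ge 2$, by counting
the records along a varifold.
\end{itemize}

\section{Systoles and stationary varifolds}
\label{sec:varifolds}

It is convenient to forget homology and to work with stationary integral
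varifolds, see \cite{Al}. These include all closed minimal submanifolds.

\begin{defn} \label{def:mass}
For a closed Riemannian manifold $Y$, let $m_k(Y)$ be the infimum of the masses
of non-zero stationary integral $k$-varifolds in $Y$.
\end{defn}

\begin{thm} \label{thm:varifold}
Let $X$ be a closed arithmetic hyperbolic manifold of simplest type, of
dimension $n\ge 3$. Then $X$ has finite covers $Y_j$, with injectivity radius
tending to infinity, such that for every $\varepsilon>0$ and all large $j$,
\begin{subequations} \label{eq:bounds}
\begin{alignat}{2}
m_k(Y_j)&\ge \vol(Y_j)^{1-\varepsilon}
&\qquad&\text{for } \tfrac{n+1}{2}<k<n, \label{eq:high}\\
m_k(Y_j)&\ge \vol(Y_j)^{\frac{k-1}{n-1}-\varepsilon}
&\qquad&\text{for } 2\le k<n. \label{eq:all}
\end{alignat}
\end{subequations}
\end{thm}

The two inequalities are proved in sections \ref{sec:high} and~\ref{sec:all}.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:varifold}]
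By Millson and Raghunathan \cite{MR}, the manifold $X$ has a finite cover whose
Betti numbers $b_0,\dots,b_n$ are all positive. Apply Theorem~\ref{thm:varifold}
to that cover. Betti numbers do not decrease in finite covers, so all systoles
of the $Y_j$ are finite.

Every non-zero class in $H_k(Y_j;A)$ contains an integral current, or a
rectifiable flat chain mod $m$, of least mass; see \cite{Fe}, \cite{Fl}.
The associated varifold is non-zero, integral, and stationary, and has the same
mass. Hence $\sys_k(Y_j;A)\ge m_k(Y_j)$. If $k<\frac{n-1}{2}$, then
$n-k>\frac{n+1}{2}$. So \eqref{eq:main} follows from \eqref{eq:all} in
dimension $k$ and \eqref{eq:high} in dimension $n-k$.
\end{proof}

\begin{rem} \label{rem:other}
For $n\ge 4$ and $2\le k<n$, the exponent in \eqref{eq:all} is larger than the
exponent $k(k+1)/n(n+1)$ of geodesic submanifolds in congruence covers. For
surfaces in $4$-manifolds it is $1/3$, whereas the examples of \cite{GL} cannot
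exceed $3/10$. Note also that $m_1(Y)\le C_n\vol(Y)^{1/n}$ for every closed
Riemannian manifold, by A.~Nabutovsky and R.~Rotman~\cite{NR}. By
\eqref{eq:high}, the analogous bound $m_k\le C_n\vol^{k/n}$ is false for
$\frac{n+1}{2}<k<n$, even in constant curvature.
\end{rem}

For the rest of this section, fix a non-zero stationary integral $k$-varifold in
hyperbolic space $\H^n$, with $2\le k<n$. Let $\mu$ be its weight measure and
$S$ the support of $\mu$. Stationarity means that for every compactly supported
vector field, the divergence along the tangent planes has integral zero.
We write $\tr_P$ for the trace on a $k$-plane $P$, and $\nabla^P$ for the
component of a gradient in $P$. All balls are closed. We shall use the standard
density bound (\cite{Al}, \cite{An}): there is $c_0=c_0(n)>0$ such that
\begin{equation} \label{eq:density}
\mu(B(x,1))\ge c_0\qquad\text{for all } x\in S.
\end{equation}

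The first lemma is a form of Anderson's monotonicity formula. We give the proof
in the form used in \cite{FL}.

\begin{lem} \label{lem:growth}
For all $x\in\H^n$ and $R\ge 4$, we have
\[
\mu(B(x,R-1))\ge e^{(k-1)(R-4)}\,\mu(B(x,1)).
\]
\end{lem}

\begin{proof}
Let $r=\dist(x,\cdot)$ and $u=\log\cosh r$. Then $r-1\le u\le r$,
$|\nabla u|\le 1$, and $\Hess u=g-du^2$, where $g$ is the hyperbolic metric.
Thus $\tr_P\Hess u\ge k-1$. Let $\eta$ be a smooth non-increasing function,
equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$M(s)=\int\eta(u-s)\,d\mu$. Stationarity, applied to the field
$\eta(u-s)\nabla u$, gives $M'(s)\ge(k-1)M(s)$. Finally,
$M(1)\ge\mu(B(x,1))$ and $M(R-3)\le\mu(B(x,R-1))$.
\end{proof}

The second lemma says that $S$ cannot be fenced in by a few distant half-spaces.

\begin{lem} \label{lem:fence}
There is $c_1=c_1(n)>0$ with the following property. Let $y\in S$ and $R>0$.
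If $S\cap\partial B(y,R)$ is covered by finitely many closed half-spaces $Q_a$,
then
\begin{equation} \label{eq:fence}
\sum\nolimits_a e^{-(k-1)\dist(y,Q_a)}\ge c_1.
\end{equation}
\end{lem}

\begin{proof}
We first recall the maximum principle (compare \cite{Wh}): if $U$ is smooth and
$\tr_P\Hess U<0$ for every $k$-plane $P$ at a point $z\in S$, then $U|_S$ does
not have a local minimum at $z$. Suppose it does. After adding
$\dist(z,\cdot)^4$ to $U$, we find a ball $B$ about $z$ on which the inequality
holds for all planes, and such that $U>U(z)$ on $(S\cap B)\setminus\{z\}$.
Choose a smooth non-increasing function $\theta\ge 0$ such that $\theta(U(z))>0$
and $\theta(U)$ vanishes near $S\cap\partial B$. The field $\theta(U)\nabla U$
can then be cut off so that it is unchanged near $S\cap B$ and zero near the
rest of $S$. On $B$ its divergence along $P$ is
$\theta(U)\tr_P\Hess U+\theta'(U)|\nabla^PU|^2$. This is non-positive, and
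negative near $z$, which contradicts stationarity.

We may assume that $y$ lies in no $Q_a$. Let $t_a$ be the signed distance to
$\partial Q_a$, positive outside $Q_a$. It is smooth, and
$\Hess t_a=\tanh t_a\,(g-dt_a^2)$. Put
$F(t)=\int_t^\infty(\cosh s)^{1-k}\,ds$. Since $F''=-(k-1)\tanh t\cdot F'$,
we have
\begin{equation} \label{eq:barrier}
\tr_P\Hess F(t_a)=k\,F'(t_a)\tanh t_a\,\bigl(1-|\nabla^Pt_a|^2\bigr)\le 0
\qquad\text{outside } Q_a.
\end{equation}
For $\delta>0$, let $U=\sum_aF(t_a)-\delta\cosh\dist(y,\cdot)$. Outside
$\bigcup Q_a$ we have $\tr_P\Hess U<0$ for all $P$. By the hypothesis and the
maximum principle, the minimum of $U$ on $S\cap B(y,R)$ is attained in some
$Q_a$. Hence $U(y)\ge F(0)-\delta\cosh R$. Letting $\delta\to 0$, we obtain
$\sum_aF(t_a(y))\ge F(0)$. Since $F(t)\le 2^{k-1}e^{-(k-1)t}$, this proves
\eqref{eq:fence}.
\end{proof}

\section{Colored walls and abelian covers}
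\label{sec:walls}

Let $\mathbf k\subset\R$ be a totally real number field, with ring of integers
$\cO$. Let $\langle\,,\rangle$ be a symmetric bilinear form on $\cO^{n+1}$, with
values in $\cO$. Assume that it has signature $(n,1)$, that its other Galois
conjugates are positive definite, and that it is anisotropic over $\mathbf k$.
An example is $-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2$. Identify $\H^n$ with one sheet
of $\{\langle x,x\rangle=-1\}$ in $\R^{n+1}$. Let $\Gamma$ be a torsion-free
subgroup of finite index in the special orthogonal group of the form over $\cO$,
preserving this sheet. Then $\Gamma\backslash\H^n$ is a closed manifold. The
closed arithmetic manifolds {\em of simplest type} are those that have a finite
cover of this kind. We may therefore assume that $X=\Gamma\backslash\H^n$.

Fix a point $o\in\H^n$. From now on, $c$ and $C$ denote positive constants that
depend only on these data and on the set $\cW$ chosen below. Their values may
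change from line to line.

A vector $v\in\cO^{n+1}$ with $\langle v,v\rangle>0$ determines a hyperplane
$H_v=v^\perp\cap\H^n$. We say that $v$ {\em separates} two points $x,y$ if
exactly one of the numbers $\langle v,x\rangle$, $\langle v,y\rangle$ is
positive. In that case $H_v$ meets the segment $[x,y]$.

\begin{lem} \label{lem:walls}
There is a union $\cW$ of finitely many $\Gamma$-orbits of such vectors with the
following properties.
\begin{enumerate}
\item For each unit ball, at most $C$ vectors $v\in\cW$ have $H_v$ meeting that
ball. \label{w1}
\item If $\dist(x,y)=\ell$ and $1\le s\le\ell-1$, then some $v\in\cW$ separates
$x$ from $y$ and satisfies $\dist(x,H_v)\ge s-2$ and
$\dist(y,H_v)\ge\ell-s-2$. \label{w2}
\end{enumerate}
\end{lem}

\begin{proof}
The set $\mathbf k^{n+1}$ is dense in $\R^{n+1}$. Hence, for every unit tangent
vector, some $H_v$ crosses the corresponding geodesic at a time in $(-1,1)$ and
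at an angle greater than $\pi/4$. This is an open condition on the tangent
vector, and the unit tangent bundle of $X$ is compact. So finitely many orbits
of vectors $v$ serve for all tangent vectors. Let $\cW$ be their union.

In (\ref{w2}), choose $H_v$ crossing $[x,y]$ at an angle $\theta>\pi/4$, at
distance $s'\in(s-1,s+1)$ from $x$. Then
$\sinh\dist(x,H_v)=\sinh s'\sin\theta\ge\sinh(s'-1)$, and likewise for $y$.

The numbers $\langle v,v\rangle$, $v\in\cW$, form a finite set. Hence the other
Galois conjugates of the vectors $v\in\cW$ are bounded. Moreover,
$|\langle v,o\rangle|=\langle v,v\rangle^{1/2}\sinh\dist(o,H_v)$, and the
quadratic form $\langle v,v\rangle+2\langle v,o\rangle^2$ is positive definite.
It follows that
\begin{equation} \label{eq:size}
|v|\le Ce^{\dist(o,H_v)}.
\end{equation}
Only finitely many elements of $\cO$ have all their conjugates below a given
bound. Since $\Gamma$ moves any point to within distance $C$ of $o$, we
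get~(\ref{w1}).
\end{proof}

We call the elements of $\cW$ {\em walls}. When we speak of the distance to a
wall $v$, or of a wall meeting a set, we refer to $H_v$. A {\em cell} is a
maximal subset of $\H^n$ no two points of which are separated by a wall. The
cells partition $\H^n$, and $\Gamma$ permutes them.

\begin{lem} \label{lem:count}
\begin{enumerate}
\item Each cell has diameter at most $2$. The number of cells meeting a set is
at most $C$ times the volume of its $1$-neighborhood. \label{c1}
\item Let $H$ be a hyperplane with $\dist(x,H)\ge t$. The points $y\in B(x,r)$
such that $[x,y]$ meets $H$ form a set of volume at most $Ce^{(n-1)(r-t)}$.
\label{c2}
\end{enumerate}
\end{lem}

\begin{proof}
The bound on the diameter follows from Lemma~\ref{lem:walls}(\ref{w2}). By
Lemma~\ref{lem:walls}(\ref{w1}), a unit ball meets at most $C$ cells. Covering
the given set by unit balls about a maximal $1$-separated subset proves
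(\ref{c1}). In (\ref{c2}) we may assume $t>0$. The rays from $x$ that meet $H$
fill a cone of half-angle $\alpha$, where $\sin\alpha=1/\cosh\dist(x,H)$. This
cone occupies a fraction at most $Ce^{-(n-1)t}$ of $B(x,r)$.
\end{proof}

Now let $R$ be a large integer, and put $p=\lceil e^{6R}\rceil$. Let $\Gamma_p$
be the kernel of reduction mod $p$ on $\Gamma$, and let
$X_p=\Gamma_p\backslash\H^n$. The {\em color} of a wall $v$ is its class in
$\Omega=(\cO/p\cO)^{n+1}$. The group $\Gamma_p$ preserves colors.

\begin{lem} \label{lem:colors}
For $R$ sufficiently large:
\begin{enumerate}
\item No ball of radius $5R$ meets two walls of the same color. \label{k1}
\item Each $\gamma\ne 1$ in $\Gamma_p$ moves every point by more than $5R$.
\label{k2}
\item The volume of $X_p$ and the number of $\Gamma_p$-orbits of cells are at
most $e^{CR}$. \label{k3}
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $v\ne v'$ have the same color and meet a ball of radius $5R$.
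Applying an element of $\Gamma$, we may assume that the center is within
distance $C$ of $o$. Some coordinate of $v-v'$ is a non-zero element of $p\cO$,
so its field norm is at least $p$ in absolute value. By \eqref{eq:size} and the
boundedness of the other conjugates, this norm is at most $Ce^{5R}$. For large
$R$ this is a contradiction, which proves (\ref{k1}).

If $\gamma\in\Gamma_p$ moves a point by at most $5R$, then a $\Gamma$-conjugate
$\gamma'\in\Gamma_p$ moves $o$ by at most $5R+C$. The entries of $\gamma'-1$ lie
in $p\cO$, have size at most $Ce^{5R}$, and have bounded other conjugates. As
before they vanish, which proves (\ref{k2}). Finally,
$[\Gamma:\Gamma_p]\le|\cO/p\cO|^{(n+1)^2}\le e^{CR}$, and $\Gamma$ has finitely
many orbits of cells.
\end{proof}

Let $E=\F_2^{\,\Omega}$. The support of a vector in $E$ is a set of colors.

\begin{defn} \label{def:record}
The {\it record} of a pair $x,y\in\H^n$ is the vector $w(x,y)\in E$ that counts,
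mod $2$, the walls of each color separating $x$ from $y$.
\end{defn}

The record is symmetric, and depends only on the cells of $x$ and $y$. For
$\gamma\in\Gamma_p$ it satisfies
\begin{equation} \label{eq:cocycle}
w(x,y)+w(y,z)=w(x,z),\qquad w(\gamma x,\gamma y)=w(x,y).
\end{equation}
By Lemma~\ref{lem:walls}(\ref{w1}),
\begin{equation} \label{eq:weight}
|\supp w(x,y)|\le C\,(1+\dist(x,y)).
\end{equation}
If $\dist(x,y)\le R$, then no cancellation occurs: by
Lemma~\ref{lem:colors}(\ref{k1}), the support of $w(x,y)$ consists of the colors
of all the walls separating $x$ from $y$.

It follows from \eqref{eq:cocycle} that $\psi(\gamma)=w(x,\gamma x)$ does not
depend on $x$, and defines a homomorphism $\psi:\Gamma_p\to E$. Put
\begin{equation} \label{eq:parameters}
D=R^3,\qquad G=\F_2^{\,D},\qquad
J=\Bigl\lfloor\frac{(D-R^2)\log 2}{(n-1)R}\Bigr\rfloor .
\end{equation}
Note that $J\le R^2$. Our cover will be defined by the kernel of
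$\lambda\circ\psi$, where $\lambda:E\to G$ is a linear map chosen uniformly at
random. We need two properties of $\lambda$. The first is proved by the argument
of~\cite{ZP}.

\begin{prop} \label{prop:list}
With probability tending to $1$ as $R\to\infty$, the following holds. For every
$x\in\H^n$, the map $\lambda$ is at most $2^{2R}$-to-one on the set
$\{w(x,y):y\in B(x,JR)\}$.
\end{prop}

\begin{proof}
Choose one cell from each $\Gamma_p$-orbit, and a point $x_0$ in each chosen
cell. By \eqref{eq:cocycle}, every set in the statement is contained in one of
the sets
\[
W(x_0)=\{w(x_0,y):y\in B(x_0,JR+2)\}.
\]
There are at most $e^{CR}$ of these. By Lemma~\ref{lem:count}(\ref{c1}), each has
at most $Ce^{(n-1)JR}\le C\,2^{D-R^2}$ elements.

Given $2R+1$ affinely independent vectors of $E$, the probability that they have
the same image under $\lambda$ is $2^{-2RD}$. So the probability that this
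happens for some $2R+1$ such vectors in some $W(x_0)$ is at most
\[
e^{CR}\bigl(C\,2^{D-R^2}\bigr)^{2R+1}\,2^{-2RD}\le e^{CR}\,2^{-R^3}.
\]
Otherwise, each fiber of $\lambda$ in each $W(x_0)$ lies in an affine subspace of
dimension less than $2R$.
\end{proof}

The second property is spectral. Two points $x,y\in X_p$ at distance at most $R$
have lifts at distance at most $R$, and this pair of lifts is unique up to
$\Gamma_p$. So $w(x,y)$ is defined for such points. For $\xi\in\Hom(E,\F_2)$,
consider the self-adjoint operator on $L^2(X_p)$ given by
\begin{equation} \label{eq:operator}
(K_\xi f)(x)=\int_{B(x,R)}(-1)^{\xi(w(x,y))}f(y)\,dy.
\end{equation}

\begin{prop} \label{prop:norm}
With probability tending to $1$ as $R\to\infty$, every non-zero
$\chi\in\Hom(G,\F_2)$ satisfies
\begin{equation} \label{eq:norm}
\|K_{\chi\circ\lambda}\|\le 2R^7e^{(n-1)R/2}.
\end{equation}
\end{prop}

\begin{proof}
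Let $N=2D$. By a polygon we mean a sequence $x_0,x_1,\dots,x_N=x_0$ in $X_p$ with
$\dist(x_{i-1},x_i)\le R$. Polygons form a subset of $X_p^N$. Put
$\Sigma_i=\supp w(x_{i-1},x_i)$, and call the polygon {\em even} if every color
belongs to an even number of the sets $\Sigma_i$. The trace of $K_\xi^N$ is the
integral of $(-1)^{\xi(\sum_i w(x_{i-1},x_i))}$ over all polygons. Its average
over $\xi$ is therefore the measure $\mathcal M$ of the set of even polygons.
We shall show that
\begin{equation} \label{eq:even}
\mathcal M\le\bigl(R^7e^{(n-1)R/2}\bigr)^N .
\end{equation}

Consider an even polygon, and lift its $i$-th side to $\H^n$. Let $\ell_i$ be the
length of this side, rounded up to an integer. Among the walls separating
$x_{i-1}$ from $x_i$, consider those with color in
$\Sigma_1\cup\dots\cup\Sigma_{i-1}$. Let $a_i$ be the integer part of the largest
distance from $x_{i-1}$ to one of them. Define $b_i$ in the same way, using the
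colors in $\Sigma_{i+1}\cup\dots\cup\Sigma_N$ and distances from $x_i$. If there
is no such wall, the value is $0$. Thus $0\le a_i,b_i\le\ell_i\le R$. We claim
that
\begin{equation} \label{eq:ab}
a_i+b_i\ge\ell_i-7.
\end{equation}
If not, the side is longer than $a_i+b_i+7$. Lemma~\ref{lem:walls}(\ref{w2}),
with $s=a_i+3$, gives a separating wall at distance at least $a_i+1$ from
$x_{i-1}$ and at least $b_i+1$ from $x_i$. Its color belongs to $\Sigma_i$ and to
no other $\Sigma_{i'}$. This is impossible in an even polygon.

Summing \eqref{eq:ab}, we see that one of the sums $\sum(\ell_i-a_i)$ and
$\sum(\ell_i-b_i)$ is at most $N(R+7)/2$. Reversing the polygon preserves the
measure and exchanges the two sums. At the cost of a factor $2$, we may thus
consider only polygons with
\begin{equation} \label{eq:half}
\sum\nolimits_{i=1}^N(\ell_i-a_i)\le N(R+7)/2.
\end{equation}

Fix the integers $\ell_i$ and $a_i$; there are at most $(R+1)^{2N}$ choices.
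Suppose that $x_0,\dots,x_{i-1}$ are given, where $i<N$. By \eqref{eq:weight},
the set $\Sigma_1\cup\dots\cup\Sigma_{i-1}$ contains at most $CNR$ colors. Each of
them is carried by at most one wall meeting $B(x_{i-1},R)$. If $a_i>0$, the next
side meets one of these walls that lies at distance at least $a_i$ from
$x_{i-1}$. By Lemma~\ref{lem:count}(\ref{c2}), the point $x_i$ is then confined
to a set of volume at most $CNR\,e^{(n-1)(\ell_i-a_i)}$. The same bound is
obvious if $a_i=0$. Integrating over $x_{N-1},\dots,x_0$, and using
$\ell_N\ge a_N$ and \eqref{eq:half}, we obtain
\[
\mathcal M\le 2\vol(X_p)\,(R+1)^{2N}(CNR)^N e^{(n-1)N(R+7)/2}.
\]
Since $N=2R^3$ and $\vol(X_p)\le e^{CR}$, this gives \eqref{eq:even} for large~$R$.

For each $\chi\ne 0$, the functional $\chi\circ\lambda$ is uniformly distributed.
As $N$ is even, $\|K_\xi\|^N\le\tr K_\xi^N$. By \eqref{eq:even} and Markov's
inequality, \eqref{eq:norm} fails for a given $\chi$ with probability at most
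$2^{-N}$. It therefore fails for some $\chi$ with probability at most $2^{-D}$.
\end{proof}

For each large $R$, fix a map $\lambda$ that satisfies the conclusions of
Propositions \ref{prop:list} and~\ref{prop:norm}. Define
\begin{equation} \label{eq:cover}
\phi=\lambda\circ\psi,\qquad Y=Y_R=\ker\phi\,\backslash\H^n,\qquad
\Phi(x)=\lambda(w(o,x)).
\end{equation}
By \eqref{eq:cocycle}, we have $\Phi(\gamma x)=\Phi(x)+\phi(\gamma)$ for
$\gamma\in\Gamma_p$. Hence $\Phi$ descends to a map $Y\to G$.

The homomorphism $\phi$ is onto. Otherwise $\chi\circ\phi=0$ for some
$\chi\ne0$. The function $(-1)^{\chi\circ\Phi}$ would then descend to $X_p$ and
be an eigenfunction of $K_{\chi\circ\lambda}$, with eigenvalue $\vol B(o,R)$.
This contradicts \eqref{eq:norm}. Thus $Y\to X_p$ is a regular cover with
group $G$, and
\begin{equation} \label{eq:volume}
c\,2^D\le\vol(Y)\le e^{CR}\,2^D .
\end{equation}
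The injectivity radius of $Y$ exceeds $2R$, by Lemma~\ref{lem:colors}(\ref{k2}).
The manifolds $Y_R$ are the covers in Theorem~\ref{thm:varifold}.

\section{Varifolds of small codimension}
\label{sec:high}

When $k>(n+1)/2$, the growth in Lemma~\ref{lem:growth} is faster than
\eqref{eq:norm} allows for a function with zero mean on the fibers of
$Y\to X_p$. We conclude, in the manner of \cite{FL}, that a varifold must visit a
large part of some fiber.

\begin{proof}[Proof of Theorem~\ref{thm:varifold}, inequality \eqref{eq:high}]
Let $Z$ be a non-zero stationary integral $k$-varifold in $Y$, and let $\mu$ be
the weight measure of its lift to $\H^n$. The function $f(x)=\mu(B(x,1))$
descends to a non-zero element of $L^2(Y)$. Let $K$ be the operator on $L^2(Y)$
that integrates over balls of radius $R$. By Fubini's theorem and
Lemma~\ref{lem:growth},
\begin{equation} \label{eq:sub}
(Kf)(x)\ge\vol B(o,1)\cdot\mu(B(x,R-1))\ge c\,e^{(k-1)R}f(x).
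\end{equation}

The space $L^2(Y)$ is the orthogonal sum of its $G$-isotypic components. The
component of $\chi$ consists of the functions $(-1)^{\chi\circ\Phi}h$ with
$h\in L^2(X_p)$, and $K$ acts on it by $h\mapsto K_{\chi\circ\lambda}h$. Let
$f_0$ be the average of $f$ over $G$. From \eqref{eq:sub} and \eqref{eq:norm} we
obtain
\[
c\,e^{(k-1)R}\|f\|^2\le\int_Y f\,Kf\le
Ce^{(n-1)R}\|f_0\|^2+2R^7e^{(n-1)R/2}\|f\|^2 .
\]
Since $k-1\ge n/2$, the last term is at most half of the left side for large
$R$. Hence
\begin{equation} \label{eq:old}
\|f_0\|^2\ge e^{-CR}\|f\|^2 .
\end{equation}

Let $\nu$ be the largest number of points at which $f$ is positive in a single
fiber of $Y\to X_p$. The Cauchy--Schwarz inequality in the fibers gives
$\|f_0\|^2\le\nu\,2^{-D}\|f\|^2$. By \eqref{eq:old}, we have
$\nu\ge e^{-CR}2^D$. The balls of radius $2$ about these $\nu$ points are
embedded and disjoint. Each contains a unit ball centered on the support of
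$Z$. So \eqref{eq:density} gives
\[
\mass(Z)\ge c_0\,e^{-CR}\,2^D .
\]
In view of \eqref{eq:volume} and $D=R^3$, this proves \eqref{eq:high}.
\end{proof}

\section{Varifolds of arbitrary dimension}
\label{sec:all}

For $k\le(n+1)/2$ the preceding argument gives nothing. Instead, we follow the
varifold over the distance $JR$, which is of order $R^3$ and so far beyond the
scale $R$ of Lemma~\ref{lem:colors}. We show that over this whole distance the
records keep multiplying at the rate $e^{k-1}$, up to a small loss.

\begin{lem} \label{lem:records}
Let $S\subset\H^n$ be the support of a stationary integral $k$-varifold, with
$2\le k<n$, and let $x\in S$. For $R$ sufficiently large, independently of $S$
and $x$, the function $w(x,\cdot)$ takes at least
\begin{equation} \label{eq:records}
e^{(k-1)JR}\,R^{-CJ}\,e^{-CR}
\end{equation}
different values on $S\cap B(x,JR)$.
\end{lem}

\begin{proof}
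Write $w(y)=w(x,y)$, and let $\Lambda=\ker\psi$. The function $w$ is constant on
cells, and
\begin{equation} \label{eq:equivariant}
w(\gamma y)=w(y)+\psi(\gamma)\qquad\text{for }\gamma\in\Gamma_p.
\end{equation}
For $0\le i\le J$, let $\cA_i$ be the set of $\Lambda$-orbits of the cells that
meet $S\cap B(x,iR)$. By \eqref{eq:weight} and \eqref{eq:equivariant}, we have
$|\supp w|\le R^4$ on every cell in these orbits. We shall prove that
\begin{equation} \label{eq:step}
|\cA_{i+1}|\ge e^{(k-1)R}\,R^{-C}\,|\cA_i|\qquad\text{for } i<J.
\end{equation}

Put $\rho=5\log R$. Call a wall {\em old} for a point $y$ if its color lies in
$\supp w(y)$ and its distance from $y$ lies in $[\rho,R]$. Call a pair $(y,y')$
{\em fresh} if $\dist(y,y')=R$ and no wall that is old for $y$ separates $y$
from $y'$. The group $\Lambda$ carries fresh pairs to fresh pairs. We count
fresh pairs, first from their initial points and then from their endpoints.

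\smallskip
{\em Counting forward.} For each orbit in $\cA_i$, choose a point
$y\in S\cap B(x,iR)$ in one of its cells. Let $q$ be the number of cells that
contain a point $y'\in S$ with $(y,y')$ fresh. Call them the {\em successors} of
the orbit.

We cover $S\cap\partial B(y,R)$ by half-spaces. If $(y,y')$ is not fresh, then
$y'$ lies in the closed half-space beyond an old wall. This half-space is at
distance at least $\rho$ from $y$. By Lemma~\ref{lem:colors}(\ref{k1}), there are
at most $R^4$ old walls. If $(y,y')$ is fresh, then the cell of $y'$ lies in
$B(y',2)$, and hence in a half-space at distance $R-2$ from $y$.
Lemma~\ref{lem:fence} now gives
\[
R^4e^{-(k-1)\rho}+q\,e^{-(k-1)(R-2)}\ge c_1 .
\]
As $k\ge2$, the first term is at most $1/R$. For large $R$ we conclude that
\begin{equation} \label{eq:forward}
q\ge c\,e^{(k-1)R}.
\end{equation}
The orbits of the successors belong to $\cA_{i+1}$. They are distinct, by
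Lemma~\ref{lem:colors}(\ref{k2}), because the successors lie in $B(y,R+2)$.

\smallskip
{\em Counting backward.} Fix a cell $\sigma$ whose orbit belongs to $\cA_{i+1}$,
and a point $z\in\sigma$. Let $T$ be the set of points $y$ such that $(y,y')$ is
fresh for some $y'\in\sigma$. If an orbit in $\cA_i$ has a successor in
$\Lambda\sigma$, then, translating by $\Lambda$, we see that one of its cells
meets $T$. So it suffices to bound the number of cells that meet $T$.

Let $(y,y')$ be fresh, with $y'\in\sigma$. By Lemma~\ref{lem:walls}(\ref{w2}),
with $s=\rho+2$, some wall $v$ separates $y$ from $y'$ and satisfies
\[
\dist(y,H_v)\ge\rho,\qquad \dist(y',H_v)\ge R-\rho-4 .
\]
Since the pair is fresh, the color of $v$ is not in $\supp w(y)$. It is in
$\supp w(y,y')$, because $\dist(y,y')=R$. It therefore lies in the support of
$w(y)+w(y,y')=w(y')=w(z)$. Moreover, $v$ meets $B(z,R+2)$. By
Lemma~\ref{lem:colors}(\ref{k1}), the cell $\sigma$ thus leaves at most $R^4$
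possibilities for~$v$.

As $\rho>1$, and as $z$ and $y'$ lie in one cell, the wall $v$ separates every
point of $B(y,1)$ from $z$. We also have $B(y,1)\subset B(z,R+3)$ and
$\dist(z,H_v)\ge R-\rho-6$. By Lemma~\ref{lem:count}(\ref{c2}), the
$1$-neighborhood of $T$ has volume at most $CR^4e^{(n-1)(\rho+9)}$. By
Lemma~\ref{lem:count}(\ref{c1}), the set $T$ meets at most $R^C$ cells.

\smallskip
Thus each orbit in $\cA_i$ has successors in at least $c\,e^{(k-1)R}$ orbits of
$\cA_{i+1}$, while each orbit in $\cA_{i+1}$ contains successors of at most $R^C$
orbits of $\cA_i$. This proves \eqref{eq:step}. Since $|\cA_0|=1$, we get
$|\cA_J|\ge e^{(k-1)JR}R^{-CJ}$.

Finally, suppose that two cells lie in one $\Gamma_p$-orbit and have the same
value of $w$. By \eqref{eq:equivariant}, they lie in one $\Lambda$-orbit. So, by
Lemma~\ref{lem:colors}(\ref{k3}), each value of $w$ is taken on at most $e^{CR}$
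elements of $\cA_J$. This gives \eqref{eq:records}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:varifold}, inequality \eqref{eq:all}]
Let $Z$ be a non-zero stationary integral $k$-varifold in $Y$. Let $S$ be the
support of its lift to $\H^n$, and choose $x\in S$. We have
$\Phi(y)=\Phi(x)+\lambda(w(x,y))$. By Lemma~\ref{lem:records} and
Proposition~\ref{prop:list}, the map $\Phi:Y\to G$ takes at least
\[
2^{-2R}\,e^{(k-1)JR}\,R^{-CJ}\,e^{-CR}
\]
values on the support of $Z$.

On the other hand, choose a maximal subset of this support whose points are at
mutual distances greater than $2$. By \eqref{eq:density}, it has at most
$\mass(Z)/c_0$ elements. The balls of radius $2$ about them cover the support.
Each of these balls lifts to a ball meeting at most $C$ cells, so $\Phi$ takes at
most $C$ values on it. Hence $\Phi$ takes at most $C\mass(Z)$ values on the
support of $Z$.

By \eqref{eq:parameters}, we have $J\le R^2$ and $(n-1)JR\ge D\log 2-CR^2$.
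Comparing the two counts, we obtain
\begin{equation} \label{eq:final}
\mass(Z)\ge 2^{D\frac{k-1}{n-1}}\;e^{-CR^2\log R}.
\end{equation}
By \eqref{eq:volume}, $\log\vol(Y)=R^3\log2+O(R)$. So \eqref{eq:final} implies
\eqref{eq:all} for all large $R$. This completes the proof of
Theorem~\ref{thm:varifold}, and with it that of Theorem~\ref{thm:main}.
\end{proof}

\bigskip

\end{document}
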